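\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbb Z}\newcommand{\Q}{\mathbb Q}\newcommand{\R}{\mathbb R}\newcommand{\T}{\mathbb T}
\newcommand{\cO}{\mathcal O}\newcommand{\cA}{\mathcal A}\newcommand{\cB}{\mathcal B}
\newcommand{\cL}{\mathcal L}\newcommand{\cM}{\mathcal M}\newcommand{\cS}{\mathcal S}\newcommand{\cN}{\mathcal N}
\newcommand{\fa}{\mathfrak a}\newcommand{\fb}{\mathfrak b}\newcommand{\fc}{\mathfrak c}\newcommand{\fd}{\mathfrak d}
\newcommand{\fn}{\mathfrak n}\newcommand{\fp}{\mathfrak p}\newcommand{\fq}{\mathfrak q}
\newcommand{\fS}{\mathfrak S}\newcommand{\fN}{\mathfrak N}\newcommand{\fB}{\mathfrak B}
\newcommand{\ba}{\mathbf a}\newcommand{\bt}{\mathbf t}\newcommand{\bx}{\mathbf x}\newcommand{\one}{\mathbf 1}
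\newcommand{\la}{\lessapprox}\newcommand{\ga}{\gtrapprox}
\DeclareMathOperator{\ord}{ord}\DeclareMathOperator{\Tr}{Tr}\DeclareMathOperator{\vol}{vol}

\begin{document}
\title{Prime values of incomplete norm forms, uniformly in the field}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\omega$ be a root of a monic irreducible polynomial $f\in\Z[t]$ of degree $n$ and height at most $H$, and let $F=N(\sum_{i\le m}x_i\omega^{i-1})$ with $m<n$. Maynard counted the prime values of $F$ for fixed $f$ and $m\ge 3n/4$. We count them whenever $2m(m+1)>n(n+1)$, and as soon as the variables exceed a fixed power of $H$. The variables may also be confined to short boxes and to residue classes of large modulus. In particular, Linnik's theorem holds for these forms: the least prime represented is at most $H^{C(n)}$.

The main ingredient is a Type II estimate with a power saving, obtained by shifting along short lattice vectors.
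\end{abstract}
\maketitle

\section{Introduction}

The Bateman--Horn conjecture \cite{BH} and its analogues in several variables predict how often a polynomial is prime. Few cases are known when the polynomial takes only $O(x^{c})$ values up to $x$ for some $c<1$. The first were $x^2+y^4$, due to Friedlander and Iwaniec \cite{FI98}, and binary cubic forms, due to Heath-Brown \cite{HB} and Heath-Brown and Moroz \cite{HBM}. See \cite{Li,Mer} for later examples of sparse sequences of this kind.

Maynard \cite{May} found examples of arbitrarily large degree. Let $f\in\Z[t]$ be monic and irreducible of degree $n$, let $\omega$ be a root, let $K=\Q(\omega)$, and for $m<n$ put
\[F(\ba)=N_{K/\Q}(a_1+a_2\omega+\dots+a_m\omega^{m-1}).\]
He proved the expected asymptotic formula for the prime values of $F$ on $[1,X]^m$ when $m\ge 3n/4$. For $f=t^n-a$ he obtained a lower bound of the right order when $m\ge15n/22$. In both results $f$ is fixed and $X\to\infty$.

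For primes in progressions, the work of Linnik and Gallagher \cite{Gal} gives an asymptotic formula once $x$ exceeds a large power of the modulus. Thorner and Zaman \cite{TZ1} have proved the corresponding form of the Chebotarev density theorem. We obtain this degree of uniformity for $F$, and we need fewer variables than in Maynard's asymptotic formula.

\begin{thm}\label{thm:main}
Let $m<n$ be positive integers with
\begin{equation}\label{eq:range}
2m(m+1)>n(n+1).
\end{equation}
There are constants $c,C>0$ such that the following holds for all $H\ge2$ and $X\ge H^C$. Let the coefficients of $f$ have absolute value at most $H$. Let $1\le q_0\le H$ and $\ba_0\in\Z^m$ satisfy $\gcd(F(\ba_0),q_0)=1$, and let $\cB\subseteq[-X,X]^m$ be a product of intervals of length at least $X/H$. Then
\[
\sum_{\substack{\ba\in\cB\cap\Z^m,\ \ba\equiv\ba_0\ (\mathrm{mod}\ q_0)\\ |F(\ba)|\ \mathrm{prime}}}\log|F(\ba)|
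=M\Bigl(1+O\bigl(e^{-c\log X/\log H}+e^{-c\sqrt{\log X}}\bigr)\Bigr),
\]
where
\begin{gather*}
M=\fS\int_{\cB}\Bigl(1-\psi^*(\bt)(1+|F(\bt)|)^{\beta^*-1}\Bigr)d\bt\ \ge\ H^{-C}X^m,\\
\fS=\frac{q_0^{1-m}}{\varphi(q_0)}\prod_{p\nmid q_0}\Bigl(1-\frac{\nu(p)}{p^m}\Bigr)\Bigl(1-\frac1p\Bigr)^{-1},
\end{gather*}
and $\nu(p)$ is the number of zeros of $F$ modulo $p$. Here $\beta^*$ is the possible exceptional zero of a real Hecke $L$-function of $K$, and $\psi^*:\R^m\to[-1,1]$ is given by \eqref{eq:psi}. If there is no exceptional zero then $\psi^*=0$. All constants are effectively computable and depend only on $n$.
\end{thm}

\begin{cor}[The least prime]\label{cor:linnik}
Assume \eqref{eq:range}, and let $H,f,q_0,\ba_0$ be as above. There are positive integers $a_1,\dots,a_m\le H^{C(n)}$ with $\ba\equiv\ba_0\pmod{q_0}$ such that $F(\ba)$ is a prime not exceeding $H^{C(n)}$.
\end{cor}

\begin{cor}[A fixed polynomial]\label{cor:fixed}
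Assume \eqref{eq:range}, fix $f$, and take $q_0=1$. As $X\to\infty$ we have, with an effective error term,
\[\#\{\ba\in[1,X]^m\cap\Z^m:|F(\ba)|\ \mathrm{prime}\}=(\fS+o(1))\frac{X^m}{n\log X}.\]
\end{cor}

A remark in \cite[Section 11]{May} suggests that the method there might extend to $m>n/\sqrt2$. Condition \eqref{eq:range} holds whenever $n\ge4$ and $m\ge n/\sqrt2-1/8$. It therefore covers that range and goes below it for a positive proportion of all degrees, starting with $(n,m)=(10,7),(17,12),(27,19)$.

A recent preprint \cite{OAI} (see also \cite{Guo}) excludes Landau--Siegel zeros of Dirichlet $L$-functions. Combined with Stark's reduction to quadratic subfields \cite{St}, it allows one to take $\psi^*=0$, so that $M=\fS\vol\cB$. Our proofs do not use this result.

One would like to reach every $m\ge 2n/3$, the density in Heath-Brown's theorem. We have not been able to do so. Beyond binary cubics, the first case we miss is $(n,m)=(6,4)$. By Ford and Maynard \cite{FM}, for $2/3\le m/n<3/4$ an asymptotic formula based on the usual Type I and Type II information needs a Type II estimate for two factors of about equal size. That is the only place where we use the full strength of \eqref{eq:range}.

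\section{Outline of the proof}

This section is informal. Put $k=n-m$, and let $V$ be the span of $1,\omega,\dots,\omega^{m-1}$. We detect the condition $\gamma\in V$ by additive characters, and let $\cM(\gamma)$ be the contribution of the major arcs of level $X^\delta$. We show that a sum over primes in $V$ equals the sum over all primes weighted by $\cM$, with a power saving. That saving absorbs any power of $H$. The second sum is evaluated from the zeros of Hecke $L$-functions, following the treatment of the major arcs by Montgomery and Vaughan \cite{MV}.

The hard part of the comparison is a sum of $a(\alpha)b(\beta)$ over $\alpha\beta\in V$, where $\alpha$ and $\beta$ have sizes $A\ge B$ and $AB=X$. For fixed $\alpha$, the variable $\beta$ runs over a lattice whose successive minima are usually about $\ell=A^{k/m}$. We take a lattice vector $z$ of about this length, and replace $b(\beta)$ by the mean of $b(\beta+hz)$ over $h\le T$, with $T$ close to $B/\ell$. We then forget $\alpha$ and extend the sum to all pairs $(\beta,z)$. Shifting and then extending by positivity is familiar from work on character sums \cite{Bur,FI85}.

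The pairs that actually occur make up a proportion of about $\min(1,\theta)$ of all pairs, where $\theta=A^{m-k}/(B\ell)^k$. Once the major arc frequencies have been removed from $b$, its averages along our progressions have mean square $1/T$ over all pairs. So we gain if $\theta T>1$. For $A=B$ the condition $\theta>1$ reads $m>n/\sqrt2$, while $\theta T>1$ is \eqref{eq:range}. We need no asymptotic formula for the number of $\alpha$ belonging to a given pair. An upper bound is enough, and we get one by adapting a descent argument of Maynard.

\section{Notation}

We put $k=n-m$ and $r=m-k$. Condition \eqref{eq:range} forces $n>3k$. Hence $m\ge2k+1$ and $r\ge k+1$, and $r=2$ only for $(n,m)=(4,3)$.

We fix a small $\delta>0$ and a large $C_1$, both depending only on $n$, and set
\[Q=X^\delta,\qquad Y=X^{\delta^2},\qquad E=H^{C_1}e^{\sqrt{\log X}}.\]
Exponents written $O(1)$, and the constant $c>0$ in $X^{-c\delta}$, do not depend on $\delta$ or $C_1$. The constant $C$ of Theorem \ref{thm:main} is chosen last, so $\log X/\log E$ may be assumed as large as we wish. We write $U\la U'$ if $|U|\le X^{o(1)}U'$, where $o(1)\to0$ as $\log X/\log E\to\infty$, uniformly in all the data. We write $U\approx U'$ if $U\la U'\la U$. Thus $E^{O(1)}\approx1$. A quantity is \emph{negligible} if it is $\la X^{-j}$ for every fixed $j$.

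Let $\cO$ be the ring of integers of $K$, $\cO^\vee$ the inverse different, $I=[\cO:\Z[\omega]]$, and $\kappa$ the residue of $\zeta_K$ at $1$. The letter $\sigma$ runs over the $n$ embeddings of $K$. For $y\in K_\R=K\otimes\R$ put $|y|=\max_\sigma|\sigma y|$ and $e(y)=\exp(2\pi i\Tr y)$. The measure $dy$ gives $\cO$ covolume $1$. We write $\Lambda(\gamma)$ for the von Mangoldt function of the ideal $(\gamma)$. For a lattice $\Lambda_0\subset K_\R$, we write $\Lambda_0(B)$ for the set of its non-zero points $y$ with $|y|\le B$.

\section{Basic estimates}

The quantities $|\omega|$, $|\sigma\omega-\sigma'\omega|^{-1}$ for $\sigma\ne\sigma'$, $|\operatorname{disc}f|$, $I$ and $\kappa^{\pm1}$ are all at most $H^{O(1)}$. We use the following standard facts freely.
\begin{enumerate}
\item A lattice with successive minima $\lambda_1\le\lambda_2\le\cdots$ has determinant $\asymp\prod\lambda_i$, and has a \emph{reduced} basis $z_i$ with $|\sum x_iz_i|\asymp\sum|x_i|\lambda_i$. It has $\asymp\prod\max(1,B/\lambda_i)$ points $y$ with $|y|\le B$.
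\item An ideal $\fa$ has $\ll\prod_\sigma B_\sigma/N\fa$ non-zero elements $y$ with $|\sigma y|\le B_\sigma$ for all $\sigma$. By Minkowski's theorem it has an element all of whose conjugates have size $\approx(N\fa)^{1/n}$.
\item An ideal of norm at most $X^{O(1)}$ has $\la1$ divisors and $\la1$ generators of size at most $X^{O(1)}$, and $\la1$ ideals share its norm.
\end{enumerate}

Let $V_j=\{g(\omega):g\in\Q[t],\ \deg g<j\}$ and $V=V_m$. For $\deg g<n$, Euler's formula says that $\Tr(g(\omega)/f'(\omega))$ is the coefficient of $t^{n-1}$ in $g$. So the orthogonal complement of $V$ for the trace form is $V^\perp=V_k/f'(\omega)$. We identify $\bt\in\R^m$ with $\sum t_i\omega^{i-1}\in V_\R$, and put
\[\cL=q_0\Z^m,\qquad\gamma_0=\ba_0,\qquad\cA=\gamma_0+\cL,\qquad d\mu=q_0^{-m}d\bt.\]
Let $\T$ be the annihilator of $\cL$ in $K_\R/\cO^\vee$, with its Haar probability measure. Then
\begin{equation}\label{eq:detect}
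\one_\cA(\gamma)=\int_\T e(\xi(\gamma-\gamma_0))\,d\xi\qquad(\gamma\in\cO).
\end{equation}
The group $\T$ has at most $H^{O(1)}$ components, and its identity component is the image of $V^\perp_\R$. Let $d\zeta$ be the induced measure on $V_\R^\perp$. If $\widehat W(\eta)=\int W(y)e(\eta y)dy$, then Fourier inversion gives
\begin{equation}\label{eq:inv}
\int_{V_\R^\perp}\widehat W(\zeta)\,d\zeta=\int_{V_\R}W\,d\mu.
\end{equation}
For a torsion point $\xi$ put $\fq_\xi=\{x\in\cO:x\xi\in\cO^\vee\}$. For an ideal $\fa$ put $\T[\fa]=\{\xi\in\T:\xi\fa\subseteq\cO^\vee\}$. This group is dual to $\cO/(\cL+\fa)$, so
\begin{equation}\label{eq:G}
G(\fa):=\#\T[\fa]=\frac{N\fa}{[\cL:\cL\cap\fa]},\qquad G(q\cO)\le H^{O(1)}q^k.
\end{equation}

\begin{lem}[Denominators]\label{lem:den}
For $q\ge1$ and $\epsilon>0$ we have
\[\sum_{\xi\in\T,\ \ord\xi=q}\frac1{N\fq_\xi}\ll_\epsilon H^{O(1)}q^{-m+\epsilon}.\]
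\end{lem}
\begin{proof}
Let $\xi'$ be the character of $\Z[\omega]$ defined by $q_0\xi$, and let $q'$ be its order. The map $\xi\mapsto\xi'$ has fibres of size at most $H^{O(1)}$, and $q'\mid q\mid q_0Iq'$. Since $\xi'$ kills $1,\dots,\omega^{m-1}$, it is represented by $g(\omega)/(q'f'(\omega))$, where $g\in\Z[t]$ has degree less than $k$ and content prime to $q'$. Put $\fd=q'\cO+g(\omega)\cO$. Then
\[N\fq_\xi=\#(\cO\xi)\ge\#(\Z[\omega]\xi')=\frac{q'^n}{\#\bigl(\Z[\omega]/(q',g(\omega))\bigr)}\ge\frac{q'^n}{I^nN\fd}.\]
Suppose that $\fd$ arises from some $g$. For each $p\mid q'$ the reduction modulo $p$ of $\Z[\omega]/(\fd\cap\Z[\omega])$ is a quotient of $\mathbb F_p[t]/(g)$. Hence this finite group is generated by $1,\dots,\omega^{k-1}$. Its order is at least $N\fd/I$, so at most $Iq'^k/N\fd$ classes $g$ modulo $q'$ give rise to $\fd$. Now sum over $\fd\mid q'$ and over $q'$.
\end{proof}

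\section{Initial manipulations}

We first smooth the sum. Choose a smooth $W_0:V_\R\to[0,1]$, supported on the points $y\in\cB$ with $|\sigma y|\ge X/E$ and $|\sigma y-\sigma'y|\ge X/E$ for all $\sigma\neq\sigma'$. We can arrange that $W_0=1$ on $\cB$ outside $O(1)$ slabs of width $H^{O(1)}X/E$. Extend it to a function $W$ on $K_\R$ by multiplying by a bump function of width $X/E^2$ in each of the last $k$ coordinates. On the support of $W$ we then have
\begin{equation}\label{eq:supp}
X/2E\le|\sigma y|\le H^{O(1)}X,\qquad|\sigma y-\sigma'y|\ge X/2E,
\end{equation}
and the derivatives of $W$ of order $j$ may be taken to be $\ll_j(E^{O(1)}/X)^j$.

Let $\phi:V_\R^\perp\to[0,1]$ be the restriction of a fixed smooth function that equals $1$ for $|\zeta|\le1$ and $0$ for $|\zeta|\ge2$. Define $\Phi$ on $\T$ by
\[\Phi(\xi_0+\zeta)=\phi(X\zeta/Q)\qquad(\ord\xi_0\le Q,\ \zeta\in V^\perp_\R,\ |\zeta|\le2Q/X),\]
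and $\Phi=0$ elsewhere. These arcs are disjoint. Our model for $\one_\cA$ is
\[\cM(\gamma)=\int_\T\Phi(\xi)e(\xi(\gamma-\gamma_0))\,d\xi.\]

\begin{prop}[Comparison with the model]\label{prop:comp}
We have
\[\sum_{\gamma\in\cO}\Lambda(\gamma)W(\gamma)(\one_\cA-\cM)(\gamma)\la X^mY^{-1/4}.\]
\end{prop}

\begin{prop}[Primes in the model]\label{prop:model}
We have $M\ge H^{-O(1)}X^m$ and
\[\sum_{\gamma\in\cO}\Lambda(\gamma)W(\gamma)\cM(\gamma)=M\bigl(1+O(e^{-c\log X/\log E})\bigr)+O(H^{O(1)}X^m/E).\]
If there is an exceptional zero, then for some integer $q^*\ge1$
\begin{equation}\label{eq:exc}
|\psi^*|\le H^{O(1)}(q^*)^{-1/2},\qquad1-\beta^*\ge(Hq^*)^{-O(1)}.
\end{equation}
\end{prop}

\begin{proof}[Proof of Theorem \ref{thm:main} and its corollaries, assuming Propositions \ref{prop:comp} and \ref{prop:model}]
Prime ideal powers whose norm is not prime contribute $\la X^{n/2}$ to $\sum_{\gamma\in\cA}\Lambda(\gamma)W(\gamma)$, and $n/2\le m-1$. So the sum in Theorem \ref{thm:main} equals this sum up to $O(H^{O(1)}X^m(\log X)/E)$, the contribution of the slabs. If $C_1$ is large, this error and the absolute errors in the two propositions are $O(Me^{-\sqrt{\log X}/2})$. The theorem follows.

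For Corollary \ref{cor:linnik}, apply the theorem with $H_1=(4H)^n$ in place of $H$, with $X$ a large fixed power of $H_1$, and with $\cB=[X/2,X]\times[X/H_1,2X/H_1]^{m-1}$. On this box $F$ is positive.

For fixed $f$, \eqref{eq:exc} gives $|\psi^*|X^{\beta^*-1}\ll_f(\log X)^{-c}$ whatever the size of $q^*$. Also $|F(\ba)|\ge X^n(\log X)^{-2n}$ for all but $O(X^m/\log^2X)$ of the points $\ba\in[1,X]^m$, and similarly for real points. Corollary \ref{cor:fixed} follows.
\end{proof}

\section{Sieve decomposition}

For a weight $W'$ and an ideal $\fn$ put $u_{W'}(\fn)=\sum_{(\gamma)=\fn}W'(\gamma)(\one_\cA-\cM)(\gamma)$.

\begin{prop}[Type I estimate]\label{prop:I}
For $W'(y)=W(y)$ and for $W'(y)=W(y)\log|Ny|$ we have
\[\sum_{N\fd\le X^{2n/3}}\Bigl|\sum_{\fn:\ \fd\mid\fn}u_{W'}(\fn)\Bigr|\la X^m/Q.\]
\end{prop}

\begin{prop}[Type II estimate]\label{prop:II}
Let $AB\approx X$ and $X^{1/3}\la B\la X^{1/2}$. Let $\fc$ be an integral ideal with $N\fc\approx1$, and put $\Gamma=\fc^{-1}$. Let $\cS$ be a set of $\alpha\in\fc$ with $|\alpha|\le A$ and $|\sigma\alpha|\approx A$ for all $\sigma$. Let $b:\Gamma\to\mathbb C$ satisfy $|b|\le1$, and be supported where $|\beta|\le B$ and $|\sigma\beta|\approx B$ for all $\sigma$. Then
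\[\sum_{\alpha\in\cS}\Bigl|\sum_{\beta\in\Gamma}b(\beta)(\one_\cA-\cM)(\alpha\beta)\Bigr|\la X^mY^{-1/4}.\]
\end{prop}

\begin{proof}[Proof of Proposition \ref{prop:comp} assuming Propositions \ref{prop:I} and \ref{prop:II}]
Apply Vaughan's identity for ideals to $\sum\Lambda(\fn)u_W(\fn)$, with both parameters equal to $X^{n/3}$. Proposition \ref{prop:I} bounds the linear terms. What remains is a sum of $u_W(\fa\fb)$ over $N\fa,N\fb>X^{n/3}$, weighted by a function of $\fa$ times a function of $\fb$, each $\la1$. Split the norms dyadically and let $\fa$ be the larger factor.

For each $\fa$ choose $\alpha\in\fa$ with all conjugates of size $\approx(N\fa)^{1/n}$. Then $(\alpha)=\fa\fc$ with $N\fc\approx1$, and we fix $\fc$. The generators of $\fa\fb$ are the numbers $\alpha\beta$ with $\beta\in\fc^{-1}$ and $\beta\fc=\fb$, and \eqref{eq:supp} controls the conjugates of $\beta$. Finally we separate the variables in $W(\alpha\beta)$ by Fourier inversion on the group $K_\R^\times$. The transform of $W$ has $L^1$ norm at most $E^{O(1)}$, so Proposition \ref{prop:II} applies.
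\end{proof}

It remains to prove Propositions \ref{prop:I}, \ref{prop:model} and \ref{prop:II}.

\section{Type I sums}

\begin{proof}[Proof of Proposition \ref{prop:I}]
We treat $\cA$ as in \cite[Section 7]{May}. Put $D=X^{2n/3}\le X^{m-1/3}$. The set $\cA\cap\fd$ is empty or a coset of $\cL\cap\fd$. By orthogonality its density in $\cA$ is
\[\varrho(\fd)=\frac1{N\fd}\sum_{\xi\in\T[\fd]}e(-\xi\gamma_0).\]
Let $\lambda_1,\dots,\lambda_m$ be the minima of $\cL\cap\fd$, so that $\lambda_1\la D^{1/m}$. Then
\[\sum_{\gamma\in\cA\cap\fd}W'(\gamma)-\varrho(\fd)\int W'd\mu\la(X/\lambda_1)^{m-1}.\]
If $\lambda_m\le X$, this is the error in a Riemann sum with cells of diameter $O(\lambda_m)$. Otherwise each term separately obeys the bound. A non-zero $\gamma\in\cL$ is a shortest vector for $\la1$ ideals $\fd$. So the total error is $\la X^{m-1}D^{1/m}\le X^m/Q$.

For the model, let $\ord\xi_0=q\le Q$ and $|\zeta|\le2Q/X$. Poisson summation gives
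\[\sum_{\gamma\in\fd}W'(\gamma)e((\xi_0+\zeta)\gamma)=\frac1{N\fd}\sum_{\eta\in\xi_0+\fd^{-1}\cO^\vee}\widehat{W'}(\eta+\zeta).\]
A non-zero $\eta$ here lies in $(q\fd)^{-1}\cO^\vee$, so $|\eta|\ga Q^{-1}X^{-2/3}$, and these terms are negligible. The term $\eta=0$ occurs exactly when $\xi_0\in\T[\fd]$. We integrate over $\zeta$, using \eqref{eq:inv} and the decay of $\widehat{W'}(\zeta)$ for $|\zeta|\ge Q/X$. The result is $\varrho(\fd)\int W'd\mu$ with the terms $\ord\xi>Q$ omitted from $\varrho(\fd)$. By Lemma \ref{lem:den} the omitted terms contribute
\[\la X^m\sum_{\ord\xi>Q}\ \sum_{N\fd\le D,\ \fq_\xi\mid\fd}\frac1{N\fd}\la\frac{X^m}Q.\qedhere\]
\end{proof}

\section{Localized ideal counts}

In this section we prove Proposition \ref{prop:model}. Let $\chi$ run over the primitive unitary Hecke characters of $K$, of finite or infinite order. For $\gamma$ prime to the conductor $\mathfrak f$ write $\chi((\gamma))=\chi_f(\gamma)\chi_\infty(\gamma)$. We normalize $\chi$ so that $\chi_\infty$ is trivial on $\R_{>0}$. Let $q_\chi$ be the least positive integer in $\mathfrak f$. Given $s$, write
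\[\overline{\chi_\infty}(y)|Ny|^{i\Im s}=\prod_{v\mid\infty}(y_v/|y_v|)^{j_v}|y_v|^{it_v},\qquad\tau=2+\max_v(|j_v|+|t_v|),\]
with $j_v\in\{0,1\}$ at real places. We call $\max(q_\chi,\tau)$ the \emph{level} of $(\chi,s)$. A \emph{zero} is a pair $(\chi,\rho)$ with $L(\rho,\chi)=0$ and $\Re\rho\ge0$, counted with multiplicity.

\subsection{Zeros}
Let $R\ge E$. The numbers of characters and of zeros of level at most $R$ are at most $R^{O(1)}$. We quote three results about these zeros.
\begin{itemize}
\item At most one of them has $\Re\rho>1-c_0/\log R$, where $c_0=c_0(n)>0$. If it exists, it is a real zero $\beta^*$ of a real character $\chi^*$, and we call it \emph{exceptional}. This is the classical zero-free region together with the Landau--Page argument; see \cite[Chapter 5]{IK}.
\item We have $1-\beta^*\ge(Hq_{\chi^*})^{-O(1)}$, effectively \cite[Theorem $1'$]{St}.
\item For $1/2\le x\le1$, the number with $\Re\rho\ge x$ is $\ll R^{O(1-x)}$. This is the case $\mathrm{GL}_1$ of the log-free estimate \cite[Theorem 1.2]{TZ2}.
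\end{itemize}
Put $\nu_R=(1-\beta^*)\log R$ if the exceptional zero exists, and $\nu_R=1$ otherwise.

\begin{lem}[Sum over zeros]\label{lem:zeros}
If $\log X/\log R$ is large enough in terms of $n$, then the non-exceptional zeros of level at most $R$ satisfy $\sum X^{\Re\rho-1}\ll\nu_Re^{-c\log X/\log R}$.
\end{lem}
\begin{proof}
The density estimate gives $\sum X^{(\Re\rho-1)/3}\ll1$, and the zero-free region gives $X^{(\Re\rho-1)/3}\le e^{-c\log X/\log R}$. So it suffices to show that $R^{-O(1-\Re\rho)}\ll\nu_R$ when $\beta^*$ exists. We follow \cite[Section 5]{LMO}. With $t=\Im\rho$, put
\[Z(s)=\zeta_K(s)L(s,\chi^*)L(s+it,\chi)L(s+it,\chi\chi^*).\]
The Dirichlet coefficients of $-Z'/Z$ have non-negative real part. Each of the at most four poles $p$ of $Z$ can be paired with a zero at $p-1+\beta^*$. Differentiating $-Z'/Z$ a total of $2j-1$ times at $s=2$ therefore gives
\[\Re\sum_{\rho'}(2-\rho')^{-2j}\ll j(1-\beta^*),\]
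where $\rho'$ runs over the unpaired zeros of $Z$, including the trivial ones. One of these is $\Re\rho$, and $\sum|2-\rho'|^{-2}\ll\log R$. The power sum inequality \cite[Theorem 4.2]{LMO} states that if $|z_1|=\max|z_i|$, then $\Re\sum z_i^j\ge|z_1|^j/8$ for some $1\le j\le24\sum|z_i/z_1|$. Hence $(2-\Re\rho)^{-2j}\ll j(1-\beta^*)$ for some $j\ll\log R$, as required.
\end{proof}

\subsection{Local factors}
We have $W(\gamma)\cM(\gamma)=W_Q(\gamma)\sum_{\ord\xi\le Q}e(\xi(\gamma-\gamma_0))$, where
\[W_Q(y)=W(y)k_Q(y),\qquad k_Q(y)=\int_{V_\R^\perp}\phi(X\zeta/Q)e(\zeta y)\,d\zeta.\]
For a torsion point $\xi\in\T$, let $g(\chi,\xi)$ be the mean of $e(\xi u)\overline{\chi_f}(u)$ over $u\in(\cO/q\cO)^\times$, where $q$ is any common multiple of $\ord\xi$ and $q_\chi$. Put
\[s_Q(\chi)=\sum_{\ord\xi\le Q}e(-\xi\gamma_0)g(\chi,\xi),\qquad J_Q(\chi,s)=\int W_Q(y)\overline{\chi_\infty}(y)|Ny|^{s-1}dy,\]
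and let $s_\infty(\chi)$ be the corresponding sum over all torsion points.

\begin{lem}[Finite places]\label{lem:fin}
Both $s_Q(\chi)$ and $s_\infty(\chi)$ are $\ll H^{O(1)}q_\chi^{-1/2}$, and their difference is $\ll H^{O(1)}Q^{-1/2}$. Moreover
\[|s_\infty(\chi)|\le s_\infty(1)=\kappa q_0^m\fS,\qquad\fS\ge H^{-O(1)}.\]
\end{lem}
\begin{proof}
The Gauss sum $g(\chi,\xi)$ vanishes unless $\mathfrak f\mid\fq_\xi$, and its modulus is at most $(N\mathfrak f)^{1/2}/\#(\cO/\fq_\xi)^\times$. So only orders $q=q_\chi d$ occur. By Lemma \ref{lem:den}, the terms of order $q$ contribute
\[\ll H^{O(1)}q_\chi^{n/2}q^{-m+1/2}=H^{O(1)}q^{(1-r)/2}d^{-n/2}.\]
Since $r\ge2$ and $n\ge4$, summing over $d$ gives the first two claims.

The sum of $e(\xi(u-\gamma_0))$ over $\xi\in\T[q\cO]$ equals $[\cO:\cL+q\cO]$ if $u\in\cA+q\cO$, and vanishes otherwise. Letting $q\to\infty$ through the factorials, we get
\[s_\infty(\chi)=\lim_q\frac{q^n}{\#(\cO/q\cO)^\times}\ \underset{\gamma\in\cA}{\operatorname{mean}}\ \overline{\chi_f}(\gamma)\one_{(\gamma,q)=1}.\]
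Thus $|s_\infty(\chi)|\le s_\infty(1)=\prod_p\pi_p\prod_{\fp\mid p}(1-1/N\fp)^{-1}$, where $\pi_p$ is the density in $\cA$ of the elements prime to $p$. Since $\kappa=\prod_p(1-1/p)\prod_{\fp\mid p}(1-1/N\fp)^{-1}$, this product is $\kappa q_0^m\fS$. Its factor at $p$ is $1+O(p^{-2})$ when $p\nmid q_0\operatorname{disc}f$, because $m\ge2$. Every factor is at least $p^{-m}$, because $F(1,0,\dots,0)=1$ and $\gcd(F(\ba_0),q_0)=1$. This gives the lower bound.
\end{proof}

\begin{lem}[Infinite places]\label{lem:inf}
Let $-1\le\Re s\le1$. Then
\[J_Q(\chi,s)\ll E^{O(1)}\tau^{-1/2n}X^{m+\Re s-1}.\]
If $\tau>Q^2$, then $\tau^jJ_Q(\chi,s)$ is negligible for every fixed $j$. If $\tau\le Q^{1/2}$, then $J_Q(\chi,s)$ differs negligibly from $\int_{V_\R}W\overline{\chi_\infty}|F|^{s-1}d\mu$.
\end{lem}
\begin{proof}
The second claim follows by repeated integration by parts in multiplicative coordinates. The third follows from \eqref{eq:inv}, since the Fourier transform of $W\overline{\chi_\infty}|N|^{s-1}$ is then negligible for $|\zeta|\ge Q/X$.

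For the first, note that $k_Q$ is invariant under translation by $V_\R$, and that $|k_Q|$ has integral at most $H^{O(1)}X^m$ over $|y|\le H^{O(1)}X$. Also $|Ny|\ge X$ on the support of $W$. So we may assume that $\tau$ is large, and it is enough to gain a factor $E^{O(1)}\tau^{-1/2n}$ in the integral over each line $y+Xu$, $u\in\R$, through a point $y$ of the support. The derivative of the phase along this line is
\[\sum_\sigma\frac{c_\sigma}{u+\sigma y/X}=\frac{P(u)}{\prod_\sigma(u+\sigma y/X)},\qquad\max|c_\sigma|\gg\tau,\quad\deg P<n.\]
Evaluating $P$ at the points $-\sigma y/X$ and using \eqref{eq:supp}, we see that $P$ has a coefficient of size at least $\tau E^{-O(1)}$. Hence the relevant $u$ with $|P(u)|\le\tau^{1/2}$ have measure at most $E^{O(1)}\tau^{-1/2n}$. The remaining $u$ form $O(1)$ intervals on which the derivative is monotonic and of size at least $\tau^{1/2}E^{-O(1)}$. The first derivative test handles these.
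\end{proof}

\subsection{The explicit formula}
\begin{proof}[Proof of Proposition \ref{prop:model}]
Let $\xi$ have order $q$ and let $\fn$ be prime to $q$. Fourier inversion on the id\`ele class group gives
\[\sum_{(\gamma)=\fn}e(\xi\gamma)W_Q(\gamma)=\frac1\kappa\sum_{\chi:\ q_\chi\mid q}g(\chi,\xi)\chi(\fn)\frac1{2\pi i}\int_{(2)}J_Q(\chi,s)(N\fn)^{-s}ds.\]
The factor $\kappa$ is the volume of the norm one id\`ele classes for our measures. Multiply by $\Lambda(\fn)e(-\xi\gamma_0)$, and sum over $\fn$ and over $\ord\xi\le Q$. The prime powers $\fn$ that are not prime to $q$ contribute at most $Q^{O(1)}$ to either side. Now move the line of integration to $\Re s=-1/4$, where the functional equation bounds $L'/L$. By Lemma \ref{lem:inf},
\[\kappa\sum_\gamma\Lambda(\gamma)W(\gamma)\cM(\gamma)=s_Q(1)J_Q(1,1)-\sum_{\text{level}\,\le Q^2}s_Q(\chi)J_Q(\chi,\rho)+O(X^{m-1}).\]
Since $\delta$ is small, Lemma \ref{lem:zeros} shows that $\sum X^{\Re\rho-1}\ll1$ over these zeros.

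Let $R=E^{C_2}$, with $C_2$ large in terms of $n$. By Lemmas \ref{lem:fin} and \ref{lem:inf}, the zeros of level above $R$ contribute $O(X^m/E)$. With the same error we may replace $s_Q$ by $s_\infty$, and $J_Q$ by the integral over $V_\R$, in all other terms. The exceptional zero in Theorem \ref{thm:main} is the one for this value of $R$, and we define
\begin{equation}\label{eq:psi}
\psi^*(\bt)=\chi^*_\infty(\bt)\,s_\infty(\chi^*)/s_\infty(1),
\end{equation}
with $\psi^*=0$ where $F=0$. Then $-1\le\psi^*\le1$, and \eqref{eq:exc} holds with $q^*=q_{\chi^*}$.

After division by $\kappa$, the pole and the exceptional zero give
\[\fS\int W_0(\bt)\bigl(1-\psi^*(\bt)|F(\bt)|^{\beta^*-1}\bigr)d\bt=M+O(H^{O(1)}X^m/E).\]
Since $|s_\infty(\chi)|\le s_\infty(1)$, each other zero contributes at most $\fS\vol(\cB)X^{\Re\rho-1}$, with no loss of a power of $H$. By Lemma \ref{lem:zeros} their total is $\ll\nu_R\fS\vol(\cB)e^{-c\log X/\log R}$. The integrand defining $M$ is non-negative, and $|F|\ge X$ on at least half of $\cB$. Hence $M\gg\nu_R\fS\vol\cB$, and the asymptotic formula follows.

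Finally, \eqref{eq:exc} shows that either $|\psi^*|\le1/2$ or $\nu_R\ge H^{-O(1)}$. In both cases $M\ge H^{-O(1)}X^m$.
\end{proof}

\section{Some lattice estimates}

For $v\in K^\times$ put $\Lambda_v=\cO\cap v^{-1}V$, a lattice of rank $m$. Call a pair $(y,z)\in K^2$ \emph{degenerate} if $yV_k+zV_k$ has dimension less than $2k$. For a non-degenerate pair, $\Lambda_{y,z}=\Lambda_y\cap\Lambda_z$ has rank $r$, and we write $\lambda(y,z)$ for its first minimum. A primitive sublattice and its orthogonal complement in the dual lattice have the same determinant, up to the ambient covolume. Since $V^\perp=V_k/f'(\omega)$, this gives
\begin{equation}\label{eq:Delta}
\det\Lambda_{y,z}\approx\Delta(y,z):=\det\bigl(\cO\cap(yV_k+zV_k)\bigr).
\end{equation}
In the same way, $\det\Lambda_v\le H^{O(1)}|v|^k$ and $\det\Lambda_{y,z}\le H^{O(1)}(|y||z|)^k$ for $v,y,z\in\cO$.

\begin{lem}[Degenerate pairs]\label{lem:deg}
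Let $g_1,g_2\in\Q[t]$ have degree less than $m$, and regard them as binary forms of degree $m-1$. The pair $(g_1(\omega),g_2(\omega))$ is degenerate if and only if $u_1g_1=u_2g_2$ for some forms $u_1,u_2$ of degree $k-1$, not both zero. Any complex forms $g_1,g_2$ satisfying such a relation have a common factor of degree $r$.
\end{lem}
\begin{proof}
The products $u_ig_i$ have degree at most $n-2$, so they agree at $\omega$ only if they are equal. If, say, $u_2\neq0$ and $g_1\ne0$, then $g_1/\gcd(g_1,u_2)$ divides $g_2$ and has degree at least $r$. If some $g_i$ is zero, the last claim is trivial.
\end{proof}

For non-zero $v\in\cO$, let $\lambda_1,\dots,\lambda_m$ be the minima of $\Lambda_v$, and put
\[w(v)=\#\Lambda_v(\lambda_{k+1})\,(\lambda_1\lambda_{k+1})^{-m}.\]
Since $k\le m/2$ we have
\begin{equation}\label{eq:minima}
\lambda_1\lambda_{k+1}\ll(\det\Lambda_v)^{2/m}\le H^{O(1)}|v|^{2k/m}.
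\end{equation}
Suppose that $B_1\le B_2$ and that exactly $j$ of the minima are at most $B_2$. Then $\#\Lambda_v(B_1)\ll(B_1/\lambda_1)^j$ and $\#\Lambda_v(B_2)\ll\#\Lambda_v(\lambda_{k+1})(B_2/\lambda_{k+1})^j$. Therefore
\begin{equation}\label{eq:pairs}
\#\Lambda_v(B_1)\,\#\Lambda_v(B_2)\ll w(v)(B_1B_2)^m\Bigl(\frac{\lambda_1\lambda_{k+1}}{B_1B_2}\Bigr)^{m-j}.
\end{equation}

The next lemma is a version of the descent in \cite[Lemmas 11.4 and 11.5]{May}. Lemma \ref{lem:deg} makes it available for every $f$ when $n>3k$.

\begin{lem}[Descent]\label{lem:descent}
For $1\le U\le X^{O(1)}$, both of the sums
\[\Sigma_1(U)=\sum_{\substack{v\in\cO\\0<|v|\le U}}\frac{w(v)}{|v|^r},\qquad
\Sigma_2(U)=\sum_{\substack{(y,z)\in\cO^2\ \text{non-degenerate}\\|y||z|\le U}}\frac1{(|y||z|)^m\lambda(y,z)^r}\]
are $\la1$.
\end{lem}
\begin{proof}
Let $z_1,\dots,z_m$ be a reduced basis of $\Lambda_v$. The form corresponding to $vz_1$ has $O(1)$ complex factors of degree $r$, up to scalars. So by Lemma \ref{lem:deg}, the $y\in\Lambda_v$ for which $(y,z_1)$ is degenerate lie in $O(1)$ subspaces of dimension at most $k$. If $C'$ is a large constant, at least half of the vectors $y=\sum_{i\le k+1}x_iz_i$ with $|x_i|\le C'\lambda_{k+1}/\lambda_i$ avoid these subspaces. Hence $w(v)\ll\sum_y(|y||z_1|)^{-m}$, summed over those $y$. For a given non-degenerate pair $(y,z)$, the sum of $|v|^{-r}$ over $\Lambda_{y,z}(U)$ is $\la\lambda(y,z)^{-r}$. With \eqref{eq:minima}, this gives
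\[\Sigma_1(U)\la\Sigma_2(H^{O(1)}U^{2k/m}).\]

In $\Sigma_2$, restrict $|y|$ and $|z|$ to dyadic ranges ending at $B_1$ and $B_2$. A shortest vector $v$ of $\Lambda_{y,z}$ satisfies $|v|\le H^{O(1)}(B_1B_2)^{k/r}$, and $y,z\in\Lambda_v$. Since $2k^2<mr$, \eqref{eq:minima} and \eqref{eq:pairs} show that each $v$ arises from $\la w(v)(B_1B_2)^m$ pairs. Thus
\[\Sigma_2(U)\la\Sigma_1(H^{O(1)}U^{k/r}).\]
Together these replace $U$ by $H^{O(1)}U^{2k^2/mr}$. For any $\epsilon>0$, a number of steps depending only on $\epsilon$ and $n$ brings $U$ below $X^\epsilon$. There both sums are trivially at most $X^{O(\epsilon)}$.
\end{proof}

\begin{lem}[Second moment]\label{lem:second}
Let $AB\approx X$, with $A,B\ga X^{1/3}$, and let $1\le Y_1\le X^{1/3m}$. Let $v\in\cO$ run over the elements with $|\sigma v|\approx A$ for all $\sigma$ and $\#\Lambda_v(B)\ge Y_1B^m/A^k$. Then
\[\sum_v\#\Lambda_v(B)^2\la Y_1^{-1/k}A^rB^{2m}.\]
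Without the condition on $\#\Lambda_v(B)$, the sum is $\la A^rB^{2m}$.
\end{lem}
\begin{proof}
We have $B^m/A^k\ga X^{n/3-k}\ge X^{1/3}$. If $\lambda_m>B$, then \eqref{eq:minima} and \eqref{eq:pairs} give $\#\Lambda_v(B)^2\la w(v)B^{2m}X^{-2/3m}$, and Lemma \ref{lem:descent} handles these $v$.

Otherwise, since $v\Lambda_v=V\cap v\cO$, \eqref{eq:G} gives
\[\#\Lambda_v(B)\ll B^m/\det\Lambda_v\approx G(v\cO)B^m/A^k\la q^kB^m/A^k,\]
where $q$ is the exponent of the group $\T[v\cO]$. In particular $q\ga Y_1^{1/k}$. This group has at least $\varphi(q)$ elements $\xi$ of order $q$, and $v\in\fq_\xi$ for each. By Lemma \ref{lem:den}, a given $q$ therefore occurs for $\la A^nq^{-m-1}$ values of $v$. As $2k-m-1\le-2$, summing over $q$ proves the first claim. The second follows on taking $Y_1=1$.
\end{proof}

We also need a form of Ekedahl's sieve \cite{Ek} that is uniform in the coefficients; compare \cite[Lemma 11.8]{May}.

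\begin{lem}[Large common divisors]\label{lem:ek}
Let $P_1,P_2$ be non-constant integral forms, coprime over $\Q$, of bounded degree in a bounded number of variables. Suppose that their coefficients are at most $X^{O(1)}$, and that $P_1$ has content at most $X^{\delta/20}$. Let $X^{\delta/2}\le B_i\le X^{O(1)}$. Then $1\le\gcd(P_1(\bx),P_2(\bx))\le X^{\delta/3}$ for all but a proportion $\la X^{-c\delta}$ of the integer points with $|x_i|\le B_i$.
\end{lem}
\begin{proof}
Let $P$ be a non-zero integral polynomial of bounded degree and content $c_P$, and let $d\ge X^{\delta/20}c_P$. We claim that $d\mid P(\bx)$ for only a proportion $O(X^{-c\delta})$ of such a box. Cut the box into cubes of side $X^{c\delta}$, and move the origin to a corner of one cube. Suppose that the solutions in this cube lie on no hypersurface of degree at most $\deg P$. Then interpolation and Cramer's rule give $d\mid c_P\Delta_0$ for an integer $0<|\Delta_0|\le X^{O(c\delta)}$, which is impossible if $c$ is small. A hypersurface contains a proportion $O(X^{-c\delta})$ of the cube, so the claim holds.

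Let $B_1$ be the least $B_i$. After a substitution $x_i\mapsto x_i+c_ix_1$ for $i>1$, with bounded integers $c_i$, we may assume that the coefficient $a$ of $x_1^{\deg P_1}$ in $P_1$ is non-zero. This enlarges the box by a bounded factor. The resultant $P_0$ of $P_1$ and $P_2$ with respect to $x_1$ is a non-zero polynomial in the other variables $\bx'$. Discard the points with $P_0(\bx')=0$. Also discard those with $\gcd(P_1(\bx),a)>X^{\delta/10}$, using the claim for each of the $\la1$ divisors of $a$.

For a remaining point, $P_1(\cdot,\bx')$ has content at most $X^{\delta/10}$, and $\gcd(P_1(\bx),P_2(\bx))$ is one of the $\la1$ divisors of $P_0(\bx')$. Apply the claim in the variable $x_1$ to each such divisor above $X^{\delta/3}$.
\end{proof}

\begin{lem}[The determinant is usually large]\label{lem:det}
Let $\fa$ be an ideal such that the powerful part of $N\fa$ is at most $Y$. Let $U_1,U_2\le X^2$ be at least $X^{\delta/2}$ times the last minimum of $V\cap\fa$. Then all but a proportion $\la X^{-c\delta}$ of the pairs $(\gamma_1,\gamma_2)\in(V\cap\fa)^2$ with $|\gamma_i|\le U_i$ are non-degenerate and satisfy
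\[\Delta(\gamma_1,\gamma_2)\ge X^{-3\delta/4}(U_1U_2)^k.\]
\end{lem}
\begin{proof}
Write $I\gamma_i=g_i(\omega)$, where $g_i\in\Z[t]$ has degree less than $m$. Consider the maximal minors of the coefficient matrix of the $2k$ polynomials $t^jg_i$, $0\le j<k$. Up to a factor $\approx1$, $\Delta(\gamma_1,\gamma_2)$ is the largest absolute value of a minor divided by the greatest common divisor of all of them. Let $S_1$ be the minor formed from the coefficients of $t^{r-1},\dots,t^{n-2}$.

Write $N\fa=d_0d_1$, where $d_0$ is the powerful part. The part of $\fa$ above $d_1$ has residue ring $\Z/d_1\Z$, so $d_0(\omega-a)\in\fa$ for some integer $a$. As $r\ge2$, we may take
\[\gamma_1=d_0(\omega-a)\omega^{m-2},\qquad\gamma_2=d_0(\omega-a)\omega^{r-2}.\]
Then $S_1$ is a triangular determinant, equal to $\pm(Id_0)^{2k}$. So in coordinates for a reduced basis of $V\cap\fa$, the form $S_1$ is non-zero and has content at most $X^{\delta/20}$.

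By Lemma \ref{lem:deg}, the common complex zeros of the minors form a set of dimension at most $(r+1)+2k-1\le2m-2$. Hence the minors have no common factor, and a fixed integer combination $S_2$ of them is coprime to $S_1$. By Lemma \ref{lem:ek}, $\gcd(S_1,S_2)\le X^{\delta/3}$ outside an acceptable set.

It remains to show that usually $|S_1|\ge X^{-\delta/3}(U_1U_2)^k$. As a function of $(g_1,g_2)$, $S_1$ is a fixed form of bidegree $(k,k)$. Divide $g_i$ by a number $\approx U_i$ so that it lies in the unit cube. The lattice cells around our points then have diameter $\la X^{-\delta/2}$ and total volume $\approx1$. The cell of an offending point lies in the set where $|S_1|\la X^{-\delta/3}$, and this set has measure $\la X^{-\delta/6k}$.
\end{proof}

\section{Type II estimate}

We now prove Proposition \ref{prop:II}, keeping its notation. Put $\ell=A^{k/m}$, so that $B/\ell\ga X^{1/3m}$. For $\alpha\in\cS$ write $\fa=\alpha\Gamma$ and
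\[\Gamma_\alpha=\Gamma\cap\alpha^{-1}V=\alpha^{-1}(V\cap\fa).\]
By \eqref{eq:G}, $\det\Gamma_\alpha\approx\ell^m/G(\fa)$. Call $\alpha$ \emph{good} if the first minimum of $\Gamma_\alpha$ is at least $\ell/Y$ and the powerful part of $N\fa$ is at most $Y$. For good $\alpha$ we have $G(\fa)\le Y^{O(1)}$, and all minima of $\Gamma_\alpha$ are at most $\ell Y^{O(1)}$. When we apply Lemmas \ref{lem:descent} and \ref{lem:second} to elements of $\Gamma$, we first multiply them by the integer $N\fc\approx1$.

For a function $b'$ on $\Gamma$ put $\widehat{b'}(\eta)=\sum b'(\beta)e(\eta\beta)$. This is a function on $K_\R/\Gamma^\vee$, where $\Gamma^\vee=\fc\cO^\vee$. Let $\|\eta\|$ denote the distance from $\eta$ to $\Gamma^\vee$.

\subsection{Major arcs and bad elements}
Let $\fB(D,U)\subseteq\T$ be the set of points $\xi_0+\zeta$ with $D\le\ord\xi_0<2D$, $\zeta\in V_\R^\perp$ and $U\le1+X|\zeta|<2U$.

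\begin{lem}\label{lem:arcs}
Let $b'$ be supported on $|\beta|\le2B$, with $\|b'\|_2^2\la B^n$. If $\cS'\subseteq\cS$ and $DU\le BX^{-\delta}$, then
\[\int_{\fB(D,U)}\sum_{\alpha\in\cS'}|\widehat{b'}(\xi\alpha)|\,d\xi\la X^m\Bigl(\frac{\#\cS'}{A^n}\Bigr)^{1/2}\frac D{(DU)^{r/2}}.\]
If every $\alpha\in\cS'$ is good and $DU\le X^{5\delta}$, the numerator $D$ can be replaced by $Y^{O(1)}D^{1/2}$.
\end{lem}
\begin{proof}
The function $\widehat{b'}$ is its own convolution with a kernel that is $\la B^n(1+B\|\eta\|)^{-2n}$. So by Cauchy--Schwarz and Parseval,
\begin{equation}\label{eq:ls}
\int_{\fB(D,U)}\sum_{\alpha\in\cS'}|\widehat{b'}(\xi\alpha)|^2d\xi\la B^{2n}\sup_\eta\int_{\fB(D,U)}\#\{\alpha\in\cS':\|\xi\alpha-\eta\|\le1/B\}\,d\xi.
\end{equation}
Fix $\xi=\xi_0+\zeta$, and put $U_\sigma=1+X|\sigma\zeta|$. The difference $v$ of two elements counted on the right satisfies $\|\xi_0v+\zeta v\|\le2/B$ and $|\zeta v|\la U/B\le X^{-\delta}/D$. This forces $\xi_0v\in\Gamma^\vee$ and $|\zeta v|\le2/B$. Hence $v\in\fc\fq_{\xi_0}$ and $|\sigma v|\la A/U_\sigma$. Since $N\fq_{\xi_0}\prod U_\sigma\ll(DU)^n\la A^n$, the count is
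\[\la A^n\Big/\Bigl(N\fq_{\xi_0}\prod_\sigma U_\sigma\Bigr).\]
By Vandermonde's determinant, any $k$ of the $\sigma\zeta$ form a system of coordinates on $V^\perp\otimes\mathbb C$, with distortion $H^{O(1)}$. Restrict each $U_\sigma$ to a dyadic range. The set of such $\zeta$ then has measure $\la X^{-k}$ times the product of the $k$ smallest $U_\sigma$, and the other $m$ of the $U_\sigma$ are $\ga U$. By Lemma \ref{lem:den}, each value of $\ord\xi_0$ therefore contributes $\la A^nX^{-k}(DU)^{-m}$ to the integral on the right of \eqref{eq:ls}. There are $O(D)$ such values. As $\fB(D,U)$ has measure $\la D(DU)^kX^{-k}$, the first claim follows by Cauchy--Schwarz.

For the second claim, fix $\eta$. The points $\xi_0\alpha$ that occur have order less than $2D$ and lie within $\la U/B$ of $\eta$, so they all coincide. Let $q'$ be their order. Then $q'\xi_0\in\T[\fa]$, so $\ord\xi_0$ is a multiple of $q'$ not exceeding $q'G(\fa)$. Thus only $Y^{O(1)}$ orders occur.
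\end{proof}

If $\Gamma_\alpha$ has a non-zero vector shorter than $\ell/Y$, then $\fa$ divides one of the $\la A^nY^{-m}$ non-zero elements of $V\cap\cO$ of size at most $A\ell/Y$. The powerful part of $N\fa$ exceeds $Y$ for $\la A^nY^{-1/2}$ values of $\alpha$. So $\la A^nY^{-1/2}$ elements are not good. They contribute $\la X^mY^{-1/4}$ to the sum in Proposition \ref{prop:II}. For $\one_\cA$ this follows from Cauchy--Schwarz and Lemma \ref{lem:second}, and for $\cM$ it follows from Lemma \ref{lem:arcs}. From now on all $\alpha$ are good.

\subsection{Splitting the coefficients}
Put
\[Z=\begin{cases}\ell X^\delta,&r\ge3,\\ BX^{-4\delta},&r=2,\end{cases}\qquad T=\Bigl\lfloor\frac B{ZX^\delta}\Bigr\rfloor,\qquad\theta=\frac{A^r}{(BZ)^k}.\]
In both cases $Z\ge\ell X^\delta$ and $T\gg X^{3\delta}$. We claim that
\begin{equation}\label{eq:key}
T\min(1,\theta)\gg X^{3\delta}.
\end{equation}
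If $r=2$ then $k=1$ and $\theta\ge1$. If $r\ge3$ then
\[\theta T\gg A^{r-k(k+1)/m}B^{1-k}X^{-(k+2)\delta}.\]
Up to a factor $\approx1$, this is least when $A=B=X^{1/2}$. There the exponent of $X$ is
\[\frac{2m(m+1)-n(n+1)}{2m}-(k+2)\delta.\]
So \eqref{eq:key} follows from \eqref{eq:range}.

For $j=1,2,3$ let
\[\fN_j=\{\eta:\|d\eta\|\le j/Z\text{ for some integer }1\le d\le T\}.\]
Let $\Psi:K_\R\to[0,1]$ be a smooth cutoff equal to $1$ on the support of $b$. We take it to be supported where $|\beta|\le2B$ and $|\sigma\beta|\approx B$, with derivatives of order $j$ that are $\la B^{-j}$. Define $b_0$ by $\widehat{b_0}=\widehat b\,\one_{\fN_2}$, and put
\[b^\sharp=\Psi b_0,\qquad b^\flat=b-b^\sharp=\Psi(b-b_0).\]
Both have $\ell^2$ norm at most $\|b\|_2\la B^{n/2}$. The transform of $\Psi|_\Gamma$ is negligible for $\|\eta\|\ge X^\delta/B$, and $TX^\delta/B\le1/Z$. Hence $\widehat{b^\sharp}$ is negligible outside $\fN_3$, and $\widehat{b^\flat}$ is negligible on $\fN_1$.

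\begin{lem}[The structured part]\label{lem:sharp}
We have
\[\sum_{\alpha}\Bigl|\sum_\beta b^\sharp(\beta)(\one_\cA-\cM)(\alpha\beta)\Bigr|+\sum_\alpha\Bigl|\sum_\beta b^\flat(\beta)\cM(\alpha\beta)\Bigr|\le X^mY^{O(1)}Q^{-1/2}.\]
\end{lem}
\begin{proof}
If $\Phi(\xi)\ne0$, then $\|q\xi\alpha\|\la Q^2/B$ for some $q\le Q$. So $\xi\alpha\in\fN_1$, and the second sum is negligible.

By \eqref{eq:detect}, the first sum is at most $\int_\T(1-\Phi(\xi))\sum_\alpha|\widehat{b^\sharp}(\xi\alpha)|d\xi$. Only the terms with $\xi\alpha\in\fN_3$ matter. For such a term, $d\xi\alpha\equiv\eta_0\pmod{\Gamma^\vee}$ with $1\le d\le T$ and $|\eta_0|\le3/Z$. As $\alpha$ is good, $\alpha^{-1}V$ is spanned by vectors $z\in\Gamma$ with $\alpha z\in\cL$ and $|z|\le\ell Y^{O(1)}$. For each of these, $\Tr(\eta_0z)$ is an integer of modulus less than $1$, so it vanishes. Therefore
\[\zeta:=\eta_0/(d\alpha)\in V_\R^\perp,\qquad X|\zeta|\la B/dZ.\]
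The point $\xi_0=\xi-\zeta$ satisfies $d\xi_0\in\T[\fa]$, so $\ord\xi_0\le dY^{O(1)}$. Thus $\xi\in\fB(D,U)$ for some powers of two $D,U$ with $DU\le Y^{O(1)}B/Z$. If $\Phi(\xi)\ne1$ then also $DU\gg Q$. Now apply the first part of Lemma \ref{lem:arcs} if $r\ge3$, and the second part if $r=2$.
\end{proof}

\subsection{Shifting by short vectors}
It remains to treat $b^\flat$ against $\one_\cA$. For $\beta,z\in\Gamma$ put
\[g(\beta,z)=\frac1T\sum_{h=1}^Tb^\flat(\beta+hz).\]

\begin{lem}[Mean square over all progressions]\label{lem:all}
We have $\sum_{|z|\le Z}\sum_\beta|g(\beta,z)|^2\la(BZ)^n/T$.
\end{lem}
\begin{proof}
Let $\Omega\ge0$ be a Schwartz function with $\Omega(y)\ge1$ for $|y|\le1$, whose Fourier transform is supported in $|\eta|\le1$. By Parseval, the sum is at most
\[\frac1{T^2}\sum_{h,h'\le T}\int|\widehat{b^\flat}(\eta)|^2\sum_{z\in\Gamma}\Omega(z/Z)e((h-h')\eta z)\,d\eta.\]
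If $h\ne h'$, Poisson summation shows that the inner sum vanishes unless $\eta\in\fN_1$, where $\widehat{b^\flat}$ is negligible. The terms with $h=h'$ give the stated bound.
\end{proof}

By a \emph{triple} we mean $(\alpha,\beta,z)$ with $\alpha$ good, $\beta,z\in\Gamma_\alpha$, $|\beta|\le3B$ and $|z|\le Z$. Put
\[\cN=A^r(BZ)^m=\theta(BZ)^n\approx X^m(Z/\ell)^m.\]
Each $\alpha$ admits at most $Y^{O(1)}(Z/\ell)^m$ values of $z$, and there are at most $Y^{O(1)}\cN$ triples. Call a triple \emph{crowded} if $(\beta,z)$ is degenerate, or if $\#\Lambda_{\beta,z}(A)>X^\delta\max(1,\theta)$.

\begin{lem}[Few triples are crowded]\label{lem:crowd}
There are at most $X^{-c_1\delta}\cN$ crowded triples, where $c_1=c_1(n)\in(0,1)$.
\end{lem}
\begin{proof}
Note that $\alpha\in\Lambda_{\beta,z}(A)$. First consider the crowded triples with $(\beta,z)$ non-degenerate for which $\Lambda_{\beta,z}(A)$ spans a space of dimension less than $r$. For these, $X^\delta<\#\Lambda_{\beta,z}(A)\ll(A/\lambda(\beta,z))^{r-1}$, and so
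\[\#\Lambda_{\beta,z}(A)\ll X^{-\delta/r}\bigl(A/\lambda(\beta,z)\bigr)^r.\]
Summing over $(\beta,z)$ by Lemma \ref{lem:descent}, we find that there are $\la X^{-\delta/r}\cN$ such triples.

For any other crowded triple with $(\beta,z)$ non-degenerate, we have $X^\delta\theta<\#\Lambda_{\beta,z}(A)\ll A^r/\det\Lambda_{\beta,z}$. Multiplication by $\alpha$ maps $\cO$ into itself, so \eqref{eq:Delta} gives
\[\Delta(\alpha\beta,\alpha z)\ll A^{2k}\Delta(\beta,z)\la X^{-\delta}(A^2BZ)^k.\]
For each $\alpha$, apply Lemma \ref{lem:det} with $U_1=3AB$ and $U_2=AZ$. It shows that these triples and the degenerate ones number at most $X^{-c\delta}Y^{O(1)}\cN$. Since $Y=X^{\delta^2}$ and $\delta$ is small, the lemma follows.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:II}]
For each $\alpha$ there are $\ga(Z/\ell)^m$ vectors $z\in\Gamma$ with $|z|\le Z$ and $\alpha z\in\cL$. The set of $\beta$ with $\alpha\beta\in\cA$ is invariant under translation by such a $z$. So the sums of $b^\flat(\beta)$ and of $g(\beta,z)$ over this set are equal. Averaging over $z$ gives
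\begin{equation}\label{eq:shift}
\sum_\alpha\Bigl|\sum_\beta b^\flat(\beta)\one_\cA(\alpha\beta)\Bigr|\la\frac{X^m}{\cN}\sum_{\text{triples}}|g(\beta,z)|.
\end{equation}
Among the triples that are not crowded, each pair $(\beta,z)$ occurs at most $X^\delta\max(1,\theta)$ times. By Cauchy--Schwarz, Lemma \ref{lem:all} and \eqref{eq:key}, their contribution to the last sum is at most
\[Y^{O(1)}\cN^{1/2}\Bigl(X^\delta\max(1,\theta)\frac{(BZ)^n}T\Bigr)^{1/2}=Y^{O(1)}\cN\Bigl(\frac{X^\delta}{T\min(1,\theta)}\Bigr)^{1/2}\le Y^{O(1)}\cN X^{-\delta}.\]

For the crowded triples we must allow for the fact that $b^\flat$ is controlled only in $\ell^2$. Put $Y_1=X^{c_1\delta/2}$. Write $b^\flat=b_1+b_2$, where $b_2$ is the restriction of $b^\flat$ to those $\beta$ with $\#\Lambda_\beta(A)\ge Y_1A^m/B^k$. Split $g=g_1+g_2$ accordingly. By the definition of $b_1$, and by Cauchy--Schwarz and Lemma \ref{lem:second} with $A$ and $B$ interchanged,
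\[\sum_\beta|b_1(\beta)|^2\,\#\Lambda_\beta(A)\la Y_1X^m,\qquad\sum_\beta|b_2(\beta)|\,\#\Lambda_\beta(A)\la Y_1^{-1/2k}X^m.\]
For fixed $\alpha$ and $z\in\Gamma_\alpha$, averaging along $z$ does not increase the $\ell^1$ or $\ell^2$ norm on $\Gamma_\alpha$. Hence
\[\sum_{\text{triples}}|g_1|^2\le Y^{O(1)}Y_1\cN,\qquad\sum_{\text{triples}}|g_2|\le Y^{O(1)}Y_1^{-1/2k}\cN.\]
By Lemma \ref{lem:crowd} and Cauchy--Schwarz, the crowded triples contribute at most $Y^{O(1)}\cN X^{-c_1\delta/4k}$.

Since $\delta$ is small, \eqref{eq:shift} is therefore at most $X^m/Y$. The same bound holds for the sums in Lemma \ref{lem:sharp}. Together with the estimate for the elements that are not good, this proves Proposition \ref{prop:II}, and with it Theorem \ref{thm:main}.
\end{proof}

\end{document}
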